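\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{Teo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{hypo}[lemma]{Hypothesis}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\sD}{\mathscr D}
\newcommand{\sM}{\mathsf M}
\newcommand{\sA}{\mathsf A}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Quasi-linear KG and NLS on tori]{Almost global solutions for quasi-linear
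Klein-Gordon equations and longer lifespan for quasi-linear Schr\"odinger equations on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study solutions of size $\e\ll1$ of quasi-linear Hamiltonian equations on $\T^d$.
For the Klein-Gordon equation we prove almost global existence and stability in every
dimension: if the mass avoids a set of Hausdorff dimension zero, then for every $r$ and every
large $s$ the solution exists, and its $H^s$ norm is almost constant, up to time $\e^{-r}$.
The quasi-linear term may be quadratic. The lifespan previously known for $d\ge3$ was
$\e^{-8/3^-}$, for a smaller class of nonlinearities, and stability without loss of
regularity on these time scales is new also for semi-linear equations. For the quasi-linear
Schr\"odinger equation of Feola, Gr\'ebert and Iandoli we raise the lifespan from $\e^{-4}$
to $\e^{-6}$.
\end{abstract}

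\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
We ask how long small solutions of two quasi-linear Hamiltonian equations on
$\T^d:=(\R/2\pi\Z)^d$ stay small. The first is the Schr\"odinger equation
\begin{equation}\label{NLS}\tag{NLS}
\ii\pa_tu+\Delta u-V*u+\big[\Delta h(|u|^2)\big]h'(|u|^2)u-|u|^2u=0 .
\end{equation}
Here $h\in C^\infty(\R;\R)$ satisfies $h(\tau)=O(\tau^2)$ at $0$, and $V*$ multiplies the
$j$-th Fourier coefficient by $V_j:=\frac14x_j\jb j^{-\nu}$. The integer $\nu>d/2$ is fixed, and
$(x_j)$ ranges over $\mathcal O:=[-\frac12,\frac12]^{\Z^d}$, with the product measure.

The second is the Klein-Gordon equation for a real function $\psi$,
\begin{equation}\label{KG}\tag{KG}
\pa_t^2\psi+\La^2\psi+\cN(\psi)=0,\qquad \La:=\La(D),\quad\La(\xi):=\sqrt{|\xi|^2+m},\quad m>0,
\end{equation}
where $\cN$ is the $L^2$-gradient of
\[
\mathcal P(\psi):=\int_{\T^d}F(\psi,\nabla\psi)+G(\psi,\La^{1/2}\psi)\,dx .
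\]
The functions $F,G$ are real, smooth, and vanish to order at least three at the origin.

\medskip
{\bf Historical introduction for \eqref{NLS}.}
Without the quasi-linear term, small solutions are stable for times $\e^{-r}$, with $r$
arbitrary; see Bambusi-Gr\'ebert \cite{BG}, Faou-Gr\'ebert \cite{FG}, and
Bambusi-Feola-Montalto \cite{BFM} for general flat tori. Feola-Iandoli \cite{FI21} reached
such times for classes of quasi-linear equations on the circle. For $d\ge2$ the local
theory is in \cite{FI22}, and the longest lifespan we know of is $\e^{-4}$, due to
Feola-Gr\'ebert-Iandoli \cite[Theorem 1]{FGI}. Their approach is related to that of
Ionescu-Pusateri \cite{IP} for three-dimensional water waves, where the lifespan has recently
been brought to $\e^{-2}$ by Feola-Montalto-Murgante \cite{FMM}.

\medskip
{\bf Historical introduction for \eqref{KG}.}
Almost global existence and stability hold on Zoll manifolds for semi-linear equations
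\cite{BDGS} and, by work of Delort \cite{Del12,Del15}, on the circle and on spheres for
quasi-linear ones. These results use the gaps in the spectrum of $\sqrt{-\Delta}$, which are
absent on $\T^d$ for $d\ge2$.

For semi-linear equations on $\T^d$, the local time was improved by a fixed power in
\cite{Del09,FZ,FGI}. Bernier-Faou-Gr\'ebert \cite{BFG} then reached the times $\e^{-r}$, and
Bambusi-Bernier-Gr\'ebert-Imekraz \cite{BBGI} did so on every compact manifold. Both papers
lose regularity: for data in $H^s$ they keep a much weaker Sobolev norm small. Whether
the $H^s$ norm stays bounded is left open in \cite{BBGI}. See \cite{FMa} for polynomial
bounds on its growth.

For quasi-linear equations on $\T^d$, Delort-Szeftel \cite{DS} obtained the time $\e^{-2}$
for quadratic nonlinearities. If $F$ vanishes to order five and $G$ is a quartic form,
\cite[Theorem 3]{FGI} gives $\e^{-3^-}$ for $d=2$ and $\e^{-8/3^-}$ for $d\ge3$.

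\medskip
{\bf Statement of the main results.}

\begin{Teo}{\bf (Lifespan $\e^{-6}$ for NLS).}\label{thm:NLS}
Let $d\ge2$. There is $s_0=s_0(d,\nu)$ such that, for almost every $(x_j)\in\mathcal O$ and
every $s\ge s_0$, there are $c_0,\e_0>0$ with the following property. If
$\|u_0\|_{H^s}=\e\le\e_0$, then \eqref{NLS} has a unique solution
$u\in C^0([0,c_0\e^{-6}];H^s)$ with $u(0)=u_0$, and $\|u(t)\|_{H^s}\le2\e$ on this interval.
\end{Teo}

We call $m>0$ \emph{admissible} if for every $n\in\N$ there are $a_n,\gamma_n>0$ such that
\begin{equation}\label{adm}
|P(m)|\ge\gamma_n\mathrm H(P)^{-a_n}\qquad\text{for all }P\in\Z[X]\setminus\{0\}
\text{ with }\deg P\le n,
\end{equation}
where $\mathrm H(P)$ is the largest modulus of a coefficient. These are Mahler's $S$- and
$T$-numbers, and they include $e$ and $\pi$; see \cite{Bug}. There are $O(\mathrm H^n)$
polynomials of height $\mathrm H$, and the set $\{|P|<\mathrm H^{-a}\}$ is covered by $n$
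intervals of length $2\mathrm H^{-a/n}$. Hence the non-admissible masses form a set of
Hausdorff dimension zero, and for almost every $m$ one may take $a_n=n(n+2)$.

For a solution of \eqref{KG} we set $u:=(\La^{1/2}\psi+\ii\La^{-1/2}\pa_t\psi)/\sqrt2$ and
\[
\|u\|_s^2:=\|\La^su\|_{L^2}^2
=\tfrac12\|\La^{s+\frac12}\psi\|_{L^2}^2+\tfrac12\|\La^{s-\frac12}\pa_t\psi\|_{L^2}^2 .
\]
Our principal result is the following.

\begin{Teo}{\bf (Almost global existence and stability for KG).}\label{thm:KG}
Let $d\ge1$, let $m$ be admissible and let $r\in\N$. There are $\delta,s_0>0$, depending only
on $d,m,r$, such that for every $s\ge s_0$ there are $C,\e_0>0$ with the following property.
For all data with $\|u(0)\|_s=\e\le\e_0$, equation \eqref{KG} has a unique solution
\[
(\psi,\pa_t\psi)\in C^0\big([-\e^{-r},\e^{-r}];H^{s+\frac12}\times H^{s-\frac12}\big),
\]
and
\begin{equation}\label{tesi}
\big|\,\|u(t)\|_s^2-\e^2\big|\le C\e^{2+\delta}\qquad\text{for }|t|\le\e^{-r}.
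\end{equation}
\end{Teo}

{\bf Comments on the results.}
Theorem \ref{thm:KG} replaces the exponents $8/3,\,3,\,10/3,\,4$ of
\cite[Theorems 3 and 4]{FGI} by an arbitrary one, and it allows quadratic and cubic
quasi-linear terms. It is the analogue on tori of Delort's theorem on spheres; we know of no
earlier almost global result for \eqref{KG} with a quasi-linear term when $d\ge2$. For
semi-linear equations of the form \eqref{KG} it removes the loss of regularity of
\cite{BFG,BBGI}. The index $s_0$ depends on $m$ only through the exponents $a_n$, so it can be
taken the same for almost all masses.

For \eqref{NLS} we do not obtain almost global existence. The time $\e^{-6}$ is the one at
which the quasi-linear term, of degree seven, starts to affect the energy.

\medskip
{\bf Ideas of the proof.}
For \eqref{NLS} we start from the diagonalization in \cite{FGI}. We observe that the quartic
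and sextic corrections to the energy gain \emph{two} derivatives. They can therefore be
differentiated along the quasi-linear flow with no frequency truncation.

For \eqref{KG} we cut the solution at frequency $N=\e^{-\delta}$, as in \cite{Bam,BG,BFG,BBGI}.
Frequencies below $N^2$ are handled by a finite dimensional Birkhoff normal form. Frequencies
above $N^2$ solve, up to small errors, a linear wave equation whose coefficients are
polynomials in the modes below $N$.

\textsc{Resonant chains.} A monomial of these coefficients, with wave vector $k$ and time
frequency $\tau$, resonates with a large frequency $\xi$ when $k\cdot\xi/|\xi|\approx\tau$.
This happens whenever $d\ge2$ and $|\tau|<|k|$, so these terms cannot all be removed. We prove
that no succession of resonant steps, however long, changes $|\xi|$ by more than a factor
$1+N^{-1}$. The reason is that, for admissible $m$, the vectors $(\tau,k)$ never define a
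resonance tangent to the light cone. The induction on the rank that we use comes from
Nekhoroshev \cite{Nek} and from the separation of singular sites of Bourgain \cite{Bou} and
Berti-Bolle \cite{BB}, where a similar non-degeneracy appears. Quantum versions of
Nekhoroshev's argument were developed in \cite{BLM,BL} for linear equations with superlinear
dispersion and perturbations of lower order.

\textsc{Invariant weights.} From the chains we build a smooth weight, close to the Sobolev
weight, which commutes exactly with all the resonant terms.

\textsc{Modified energies.} A block diagonalization, as in \cite{Del15,BD,FGI}, and a resonant
normal form turn this weight into a formal invariant. One explicit correction then prevents
the truncation of the formal series from losing a derivative.

\section{Small divisors}
We normalize the measure of $\T^d$ to one and write $u=\sum u_je^{\ii j\cdot x}$. A monomial is
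$z^\alpha=\prod_{i=1}^nz_{j_i}^{\sigma_i}$, with $\sigma_i=\pm$, $z_j^+=z_j$, $z_j^-=\bar z_j$.
Its momentum is $k_\alpha:=\sum\sigma_ij_i$, and $\mu_1\ge\mu_2\ge\dots$ are the numbers
$\jb{j_i}$ in decreasing order. It is \emph{paired} if it is a product of factors $|z_j|^2$.
The Poisson bracket $\{P,H\}$ is the derivative of $P$ along
$\dot z_j=-\ii\pa_{\bar z_j}H$. In particular
\begin{equation}\label{bracket}
\Big\{z^\alpha,\sum_j b_j|z_j|^2\Big\}=-\ii\Big(\sum_i\sigma_ib_{j_i}\Big)z^\alpha .
\end{equation}

\subsection{Non-resonance conditions for (NLS)}
Set $\Omega_\alpha:=\sum\sigma_i(|j_i|^2+V_{j_i})$. The next lemma goes back to \cite{BG,FG}.

\begin{lemma}\label{lem:NRNLS}
There is $c=c(d,\nu)$ such that, for almost every $(x_j)$, one has
$|\Omega_\alpha|\gtrsim\mu_3^{-c}$ for all non-paired monomials of degree $4$ or $6$ with
$k_\alpha=0$ and $\sum\sigma_i=0$.
\end{lemma}
\begin{proof}
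For any non-paired monomial, $\sum\sigma_iV_{j_i}$ is affine in some $x_j$ with slope at least
$\mu_1^{-\nu}/4$ in modulus. Let $c'=\nu+6d+1$. Summing the measures of the bad sets, we find
that almost surely there is $\gamma>0$ such that
\begin{equation}\label{BC}
\operatorname{dist}\Big(\sum\sigma_iV_{j_i},\Z\Big)\ge\gamma\mu_1^{-c'}
\end{equation}
for all non-paired monomials of degree at most $6$. Take $\alpha$ as in the statement and
delete its two largest indices. The remaining monomial is not paired, since otherwise the two
constraints would make $\alpha$ paired. If $\mu_2^{-\nu}\le\gamma\mu_3^{-c'}$, we apply
\eqref{BC} to it; the deleted terms contribute at most $\gamma\mu_3^{-c'}/4$. Otherwise
$\mu_1\lesssim\mu_2\lesssim\mu_3^{c'/\nu}$, and we apply \eqref{BC} to $\alpha$.
\end{proof}

\subsection{Non-resonance conditions for (KG)}
From now on $m$ is admissible. Set $\tau_\alpha:=\sum\sigma_i\La(j_i)$. Let $\mathcal T_q(K)$ be
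the set of the numbers $\tau_\alpha$, where $\alpha$ has degree between $0$ and $q$ and all
$|j_i|\le K$. It is symmetric and has $O(K^{dq})$ elements.

\begin{lemma}\label{lem:NR}
For every $q$ there are $\gamma,c>0$ such that the following holds for all $K\ge1$.

$(i)$ If $\alpha$ has degree at most $q$ and all $|j_i|\le K$, then
$|\tau_\alpha|\ge\gamma K^{-c}$, unless
\begin{equation}\label{trivial}
\sum_{i:\,|j_i|^2=n}\sigma_i=0\qquad\text{for every }n .
\end{equation}

$(ii)$ Let $k_1,\dots,k_l\in\Z^d$ be linearly independent, with $|k_i|\le qK$, and let
$\tau_1,\dots,\tau_l\in\mathcal T_q(K)$. Let $v$ be the vector in the span of the $k_i$ such that
$k_i\cdot v=\tau_i$ for all $i$. Then $\big|1-|v|^2\big|\ge\gamma K^{-c}$.
\end{lemma}
\begin{proof}
Let $n_1,\dots,n_p$, with $p\le dq$, be the distinct values of $|j|^2$ involved, and put
$y_i=\sqrt{n_i+m}$. In case $(i)$, $\tau_\alpha=Q(y)$ with $Q(Y)=\sum b_iY_i$, where the $b_i$ are
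integers, not all zero. In case $(ii)$, let $g\ge1$ be the Gram determinant of the $k_i$. Then
$gv=\sum b_iy_i$ with $b_i\in\Z^d$, and
\[
g^2(1-|v|^2)=Q(y),\qquad Q(Y):=g^2-\sum_{i,i'}(b_i\cdot b_{i'})Y_iY_{i'} .
\]
In both cases $g$ and the $b_i$ are bounded by a power of $K$. The product
\[
P(X):=\prod_{\epsilon\in\{\pm1\}^p}Q\big(\epsilon_1\sqrt{n_1+X},\dots,\epsilon_p\sqrt{n_p+X}\big)
\]
belongs to $\Z[X]$ and has bounded degree. Its height, and the value of each factor at $X=m$,
are bounded by a power of $K$. By \eqref{adm} it is enough to show that $P\ne0$.

If $P=0$, one factor vanishes for all $X>0$. Analytic continuation around $-n_i$ changes only
the sign $\epsilon_i$, so every factor vanishes identically. In case $(i)$ this gives $b_i=0$ for
all $i$, a contradiction. In case $(ii)$, averaging over $\epsilon$ gives
$g^2=\sum|b_i|^2(n_i+X)$ for all $X>0$. Then all $b_i$ vanish and $g=0$, again a contradiction.
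\end{proof}

\subsection{Resonant chains and invariant weights}
Fix $r\in\N$, and let $N$ be large. We write $A\lesssim B$ if $A\le CB$, where $C$ may depend on
the equation and on $r,s$. We write
\[
A\preceq B\qquad\text{if}\qquad A\lesssim N^cB,
\]
where $c$ depends only on $d,m,r$ and, when a symbol is estimated, on the number of
derivatives taken. \emph{The exponent $c$ never depends on $s$.}

Put $\theta(\xi):=\xi/|\xi|$. A segment in $\R^d\setminus\{0\}$ is \emph{$\eta$-resonant}, with
label $(k,\tau)$, if it is parallel to $k$ and $|k\cdot\theta-\tau|<\eta$ at all its points. Here
$k\in\Z^d$, $0<|k|\le rN$, and $\tau\in\mathcal T_r(N)$. An \emph{$\eta$-chain} is a polygonal path
made of finitely many, possibly zero, labelled $\eta$-resonant segments.

\begin{proposition}{\bf (Confinement of chains).}\label{prop:chain}
There is $c_1=c_1(d,m,r)$ such that, for $N$ large and $\eta:=N^{-c_1}$, the endpoints
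$\xi,\xi'$ of any $\eta$-chain satisfy $\big||\xi'|-|\xi|\big|\le N^{-1}|\xi|$.
\end{proposition}
\begin{proof}
Let $\mathcal V$ be the set of the vectors $v$ in Lemma \ref{lem:NR}$(ii)$, for $q=r$ and $K=N$.
Denote by $P_M$ the orthogonal projection on a subspace $M$. Choose $b\ge2$ such that, for $N$
large,
\[
\#\mathcal V\le N^b,\qquad \big|1-|v|^2\big|\ge N^{-b}\ \ (v\in\mathcal V),\qquad
|P_My|\le N^b\max_i|k_i\cdot y|\ \ (y\in\R^d),
\]
whenever $M$ has a basis of integer vectors $k_i$ with $|k_i|\le rN$. The last inequality
follows from Cramer's rule. Set $c_1:=5bd+4b+1$ and $L_l:=N^{5bl}\eta$.

The \emph{span} $M$ of a chain is the span of the vectors $k$ in its labels, and its
\emph{rank} is $\dim M$. Its \emph{aperture} is the diameter of its image under $\theta$. We use
two facts about a chain with span $M\neq\{0\}$.

\smallskip
(A) \emph{If the aperture is at most $L$, with $L\ge\eta$, there is $v\in\mathcal V$ such that
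$|P_M\theta-v|\le2N^{2b}L$ on the whole chain.}

Indeed, choose labels $(k_i,\tau_i)$ such that the $k_i$ are a basis of $M$, and let $v$ be the
associated vector. On the whole chain $|k_i\cdot(\theta-v)|\le\eta+rNL\le2N^bL$.

\smallskip
(B) \emph{If $|P_M\theta-v|\le\beta\le N^{-b}/10$ on the whole chain, for one $v\in\mathcal V$,
then the aperture and the relative variation of $|\xi|$ are $\lesssim N^b\beta$.}

Indeed $|v|^2\le1+3\beta<1+N^{-b}$, which forces $|v|^2\le1-N^{-b}$. Hence
$1-|P_M\theta|^2\ge N^{-b}/2$ on the chain. The vector $\xi^\perp:=\xi-P_M\xi$ is non-zero and
constant along the chain, so (B) follows from
\[
|\xi|=\frac{|\xi^\perp|}{\sqrt{1-|P_M\theta|^2}},\qquad
\theta=P_M\theta+\sqrt{1-|P_M\theta|^2}\,\frac{\xi^\perp}{|\xi^\perp|}.
\]

We now show by induction on $l\le d$ that a chain of rank at most $l$ has aperture at most $L_l$.
This is clear for $l=0$. Consider a chain of rank $l\ge1$ and span $M$. We may assume that its
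aperture exceeds $4L_{l-1}$. Starting from any of its points $\xi$, we can move along it, in one
of the two directions, until $\theta$ first reaches distance $2L_{l-1}$ from $\theta(\xi)$. This
subchain has aperture in $[2L_{l-1},4L_{l-1}]$. By induction it has rank $l$, hence span $M$.
By (A), $P_M\theta(\xi)$ lies within $8N^{2b}L_{l-1}$ of $\mathcal V$.

The image of the chain under $P_M\theta$ is thus a connected set covered by at most $N^b$ balls
of radius $8N^{2b}L_{l-1}$. It therefore lies within $24N^{3b}L_{l-1}$ of a single
$v\in\mathcal V$. By (B) the aperture is $\lesssim N^{4b}L_{l-1}$, which is at most $L_l$ for $N$
large.

So every chain has aperture at most $L_d$. By (A) and (B), the relative variation of $|\xi|$ is
$\lesssim N^{3b}L_d=N^{-b-1}$.
\end{proof}

\begin{proposition}{\bf (Invariant weights).}\label{prop:weight}
There is $c_2=c_2(d,m,r)$ such that the following holds for $N$ large and $\rho:=N^{-c_2}$. Let
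$\la\ge N^2$, and let $\phi$ be a real radial function, supported in $\{1/2\le|\xi|\le2\}$ and
taken in a fixed bounded subset of $C^\infty$. Then there is a real $\Phi\in C^\infty(\R^d)$,
supported in $\{\la/3\le|\xi|\le3\la\}$, such that
\[
|\Phi(\xi)-\phi(\xi/\la)|\lesssim N^{-1},\qquad|\pa^\beta\Phi|\preceq\la^{-|\beta|},
\]
and such that $\Phi(j+k)=\Phi(j)$ whenever $j,k\in\Z^d$, $|k|\le rN$ and
\begin{equation}\label{nearres}
|\La(j+k)-\La(j)-\tau|\le\rho\quad\text{for some }\tau\in\mathcal T_r(N).
\end{equation}
\end{proposition}
\begin{proof}
Only the case $k\ne0$, $\la/4\le|j|\le4\la$ of the last property needs a proof. Let
$\la_0:=N^3/\eta$.

If $\la\le\la_0$ we take $\Phi=\phi(\cdot/\la)$. By Lemma \ref{lem:NR}$(i)$ with $q=r+2$ and
$K=5\la_0$, if $c_2$ is large then the sum in \eqref{nearres} satisfies \eqref{trivial}. Since
$|j|,|j+k|>N$, this forces $|j+k|=|j|$.

Let $\la>\la_0$. Define $\phi^*(0):=0$ and
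\[
\phi^*(\xi):=\sup\{\phi(\xi'):\ \xi'\text{ is joined to }\xi\text{ by an }\eta\text{-chain}\}.
\]
This function is constant along chains. It is lower semicontinuous, because a small translate of
a chain is a chain. By Proposition \ref{prop:chain}, $|\phi^*-\phi|\lesssim N^{-1}$, and $\phi^*$
is supported in $\{2/5\le|\xi|\le5/2\}$. Let $\zeta_\kappa$ be a standard mollifier supported in the
ball of radius $\kappa:=\eta N^{-2}$, and set $\Phi(\xi):=(\phi^**\zeta_\kappa)(\xi/\la)$. The
support property and the two bounds follow.

Assume \eqref{nearres}, with $\rho\le\eta/2$. We have
$\La(j+k)-\La(j)=k\cdot\theta(j)+O(N^2/\la)$. For $|y|\le\kappa$ and $0\le t\le1$ this gives
\[
\Big|k\cdot\theta\Big(\frac{j+tk}{\la}-y\Big)-\tau\Big|
\le\rho+C\Big(\frac{N^2}{\la}+N\kappa\Big)\le\frac\eta2+\frac{2C\eta}{N}<\eta .
\]
So the segment from $j/\la-y$ to $(j+k)/\la-y$ is $\eta$-resonant, and $\phi^*$ takes the same
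value at its endpoints. Integrating against $\zeta_\kappa(y)$ gives $\Phi(j+k)=\Phi(j)$.
\end{proof}

\section{Functional setting}
This section concerns \eqref{KG}. We write $\|\cdot\|$ for the norm of $L^2$ and for the operator
norm on $L^2$, and $(\cdot,\cdot)$ for the complex scalar product.

\begin{hypo}\label{hyp}
The pair $(\psi,\pa_t\psi)\in C^0([0,T];H^{s+\frac12}\times H^{s-\frac12})$ solves \eqref{KG}, with
$T\le\e^{-r}$ and $\|u(t)\|_s\le2\e$ on $[0,T]$. Moreover $N=\e^{-\delta}$,
$s\ge d+4+r/\delta$, and $\e$ is small.
\end{hypo}

The number $\delta>0$ will be fixed in Section \ref{sec:end}. Let $\Pi_N$ be the projector on the
frequencies $|j|\le N$, and put $\psi_<:=\Pi_N\psi$, $\psi_>:=\psi-\psi_<$, $z:=\Pi_Nu$. Then
\begin{equation}\label{tail}
\|\psi_>\|_{H^{d+3}}+\|\pa_t\psi_>\|_{H^{d+3}}\lesssim N^{d+4-s}\e\le\e^{r+1}.
\end{equation}
Let $F^\flat,G^\flat$ be the Taylor polynomials of degree $r+2$ of $F,G$. We write
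$\mathcal P^\flat,\cN^\flat$ for the corresponding functional and gradient, and we set
$F^\sharp:=F-F^\flat$, $\cN^\sharp:=\cN-\cN^\flat$. Since $\psi_<=\La^{-1/2}(z+\bar z)/\sqrt2$, the
estimate \eqref{tail} gives
\begin{equation}\label{zeq}
\dot z=X(z)+O_{L^2}(\e^{r+2}),\qquad
X(z):=-\ii\La z-\tfrac{\ii}{\sqrt2}\La^{-1/2}\Pi_N\cN^\flat(\psi_<).
\end{equation}
Let $\sD$ be the derivative along $X$, acting on polynomials in $z,\bar z$. By translation
invariance, $\sD z^\alpha$ equals $-\ii\tau_\alpha z^\alpha$ plus monomials of higher degree, with
the same momentum and with coefficients $\preceq1$.

\medskip\noindent{\bf Polynomial families of operators.} Fix $\la\ge N^2$. All bounds below are
uniform in $\la$.

\begin{definition}
$\cS^\mu$ is the class of the operators
\[
A(z)=\sum_\alpha z^\alpha e^{\ii k_\alpha\cdot x}a_\alpha(D),\qquad
\sup_{\xi\in\R^d}|\pa^\beta a_\alpha(\xi)|\preceq\la^{\mu-|\beta|}\quad\forall\beta,
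\]
where $\alpha$ runs over monomials in $(z_j^\pm)_{|j|\le N}$ of degree bounded in terms of $r$. We
denote by $A^>$ the part of degree greater than $r$, and we write $A\equiv B$ if $A-B$ has only
terms of degree greater than $r$.
\end{definition}

\begin{lemma}\label{lem:calc}
Let $A\in\cS^\mu$ and $B\in\cS^{\mu'}$.

$(i)$ One has $A^*,\sD A\in\cS^\mu$, $AB\in\cS^{\mu+\mu'}$ and $[A,B]\in\cS^{\mu+\mu'-1}$.

$(ii)$ If $A$ has no terms of degree less than $n$, then $\|A(z(t))\|\preceq\e^n\la^\mu$. For every
$A\in\cS^\mu$, $\|\frac d{dt}A(z(t))-(\sD A)(z(t))\|\preceq\e^{r+2}\la^\mu$.

$(iii)$ For a function $g(x)$, $\|[g,A(z(t))]\|\preceq\|g\|_{H^{d+2}}\la^{\mu-1}$.
\end{lemma}
\begin{proof}
The number of monomials is $\preceq1$, and $|k_\alpha|\lesssim N$. Item $(i)$ follows from
\[
e^{\ii k\cdot x}a(D)\,e^{\ii k'\cdot x}b(D)=e^{\ii(k+k')\cdot x}a(D+k')b(D),
\]
together with the mean value theorem for the commutator. Item $(ii)$ follows from
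$|z_j|\lesssim\e$ and \eqref{zeq}. For $(iii)$ use
$\|[e^{\ii k\cdot x},a(D)]\|\le|k|\,\|\nabla a\|_{L^\infty}$ and
$\sum|k||g_k|\lesssim\|g\|_{H^{d+2}}$.
\end{proof}

From now on $\la\in\{2^nN^2:n\ge0\}$. Let $\chi$ be a smooth radial function with values in $[0,1]$,
equal to $1$ on $\{1/8\le|\xi|\le8\}$ and supported in $\{1/9\le|\xi|\le9\}$. Put
$\chi_\la:=\chi(D/\la)$. We shall use the classical estimate, valid for $\sigma>0$,
\begin{equation}\label{comm}
\Big(\sum_\la\la^{2\sigma}\|[\chi_\la,g]f\|^2\Big)^{1/2}
\lesssim\|g\|_{H^{d+2}}\|f\|_{H^{\sigma-1}}+\|g\|_{H^\sigma}\|f\|_{L^\infty}.
\end{equation}
To check it, cut $g$ at frequency $\la/100$. The commutator with the lower part has norm
$\lesssim\la^{-1}\|g\|_{H^{d+2}}$ and only sees the frequencies of $f$ of size $\la$. The upper part
contributes $\lesssim\|g-\Pi_{\la/100}g\|\,\|f\|_{L^\infty}$.

\section{Linear formulation at high frequencies}

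\subsection{Para-linearization of the NLS}
We take the following from \cite{FGI}, where $T_a$ denotes the Bony-Weyl quantization of a symbol
$a$. It is symmetric when $a$ is real.

\begin{proposition}\label{prop:FGI}
Let $s$ be large and $\e$ small. Let $u$ solve \eqref{NLS} with $\|u(t)\|_{H^s}\le2\e$ on $[0,T]$.
There are a function $w$ and a real symbol $\Sigma=a_2(t,x)|\xi|^2+\vec a_1(t,x)\cdot\xi$ such that
\begin{equation}\label{weq}
\pa_tw=-\ii Lw-\ii|w|^2w+R,\qquad L:=-\Delta+V*{}+T_\Sigma,
\end{equation}
with $\|w-u\|_{H^s}+\|R\|_{H^s}\lesssim\e^7$ and $\|T_\Sigma\|_{H^s\to H^{s-2}}\lesssim\e^6$. Moreover
$\Theta:=T_{(\jb\xi^2+\Sigma)^{s/2}}$ satisfies
\[
\|\Theta-\jb D^s\|_{H^s\to L^2}+\|\pa_t\Theta\|_{H^s\to L^2}+\|[\Theta,L]\|_{H^s\to L^2}\lesssim\e^6 .
\]
\end{proposition}
\begin{proof}
Apart from the commutator, this is Lemma 6.3, Proposition 6.4 and Lemma 7.1 of \cite{FGI}, in the
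numbering of the arXiv version. These results also bound by $C\e^6$ the seminorms of $\Sigma$, of
$\pa_t\Sigma$ and of $(\jb\xi^2+\Sigma)^{s/2}-\jb\xi^s$. We have $[\Theta,V*]=[\Theta-\jb D^s,V*]$,
which is $O(\e^6)$. By \cite[Proposition 3.2]{FGI},
$[T_a,T_b]=-\ii T_{\{a,b\}}+R'(a,b)$, where $R'$ is bilinear and bounded, of order two less than the
sum of the orders of $a$ and $b$. For $a=(\jb\xi^2+\Sigma)^{s/2}$ and $b=|\xi|^2+\Sigma$ the Poisson
bracket vanishes. Since $R'(\jb\xi^s,|\xi|^2)=0$, the remainder is $O(\e^6)$.
\end{proof}

\subsection{Linearization of the KG}
We assume Hypothesis \ref{hyp}, and we sum over repeated indices $p,q=1,\dots,d$. Let
$Y:=(\psi,\nabla\psi)$, define $Y_<$ and $Y_>$ accordingly, and let
$F_{pq}:=\pa_{\psi_{x_p}}\pa_{\psi_{x_q}}F$.

\begin{lemma}\label{lem:split}
With $g_{pq}:=F_{pq}(Y)-F^\flat_{pq}(Y_<)$ one has
\[
\cN(\psi)=\cN^\flat(\psi_<)+d\cN^\flat(\psi_<)\psi_>-g_{pq}\pa_p\pa_q\psi_>+\cR,
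\]
where
\[
\|g\|_{H^{d+2}}+\|\pa_tg\|_{L^\infty}\lesssim\e^{r+1},\qquad\|g\|_{H^{s-1/2}}\lesssim\e,\qquad
\|\cR\|_{H^{s-1/2}}\lesssim N\e^{r+2}.
\]
\end{lemma}
\begin{proof}
We have $g_{pq}=F^\sharp_{pq}(Y)+\big(F^\flat_{pq}(Y)-F^\flat_{pq}(Y_<)\big)$, and $F_{pq}^\sharp$
vanishes to order $r+1$. The bounds on $g$ thus follow from \eqref{tail} and Moser's estimates.

Write $\cN(\psi)=-F_{pq}(Y)\pa_p\pa_q\psi+\cN_0(\psi)$. Here $\cN_0(\psi)$ is the sum of a smooth
function of $(\psi,\nabla\psi,\La^{1/2}\psi)$ and of $\La^{1/2}$ applied to a smooth function of
$(\psi,\La^{1/2}\psi)$. It therefore maps $H^{s+1/2}$ to $H^{s-1/2}$, with tame estimates. Then $\cR$
is the sum of
\[
\cN_0^\sharp(\psi)-F^\sharp_{pq}(Y)\pa_p\pa_q\psi_<
\]
and of the terms at least quadratic in $\psi_>$ in the polynomial
\[
\cN_0^\flat(\psi_<+\psi_>)-F^\flat_{pq}(Y_<+Y_>)\pa_p\pa_q\psi_< .
\]
Note that $\|\pa^2\psi_<\|_{H^{s-1/2}}\lesssim N\e$. The first expression vanishes to order $r+2$, so
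it is $O(N\e^{r+2})$. In the tame product estimate for the other terms only one factor carries the
high norm, so at least one factor $\psi_>$ can be bounded by \eqref{tail}.
\end{proof}

We now localize at frequency $\la$. Set $v=v_\la:=\chi_\la\psi=\chi_\la\psi_>$ and
\begin{equation}\label{ela}
\mathsf e_\la^2:=\la\|v\|^2+\la^{-1}\|\dot v\|^2,\qquad\text{so that}\qquad
\sum_\la\la^{2s}\mathsf e_\la^2\lesssim\e^2 .
\end{equation}
Let $Q$ be the projector on the frequencies $\la/6\le|j|\le6\la$. Let
$\tilde\pa_p:=\pa_p\tilde\chi(D/\la)\in\cS^1$, where $\tilde\chi\in C_c^\infty$ is real and equal to $1$
on $\{|\xi|\le9\}$. Define
\begin{gather*}
\ell(\xi):=\chi(\xi/\la)\La(\xi)+(1-\chi(\xi/\la))\la,\qquad\ell:=\ell(D),\\
\cL:=\ell^2+\chi_\la\,d\cN^\flat(\psi_<)\,\chi_\la,\qquad H:=-\tilde\pa_p\,g_{pq}\,\tilde\pa_q .
\end{gather*}
One has $\ell(\xi)\sim\la$ on $\R^d$, and $\ell^a\in\cS^a$ for $a\in\R$. The operator $\cL$ belongs to
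$\cS^2$, has degree at most $r$, and has constant term $\ell^2$. It is self-adjoint because
$d\cN^\flat$ is a Hessian. The operator $H$ is self-adjoint too. By Lemmas \ref{lem:calc} and
\ref{lem:split},
\begin{equation}\label{Hest}
\|H\|+\|\dot H\|\lesssim\e^{r+1}\la^2,\qquad\|[H,A]\|\preceq\e^{r+1}\la^{\mu+1}\quad(A\in\cS^\mu).
\end{equation}

\begin{proposition}{\bf (Localized equation).}\label{prop:loc}
One has
\[
Q(\ddot v+\cL v+Hv)=Qf_\la,\qquad\Big(\sum_\la\la^{2s-1}\|f_\la\|^2\Big)^{1/2}\lesssim N\e^{r+2}.
\]
\end{proposition}
\begin{proof}
Apply $Q\chi_\la$ to \eqref{KG} and use Lemma \ref{lem:split}. The term $\cN^\flat(\psi_<)$ has
frequencies $O(N)$ and disappears. The operator $d\cN^\flat(\psi_<)$ moves frequencies by at most
$rN\ll\la$, so $Q\big(\La^2\psi+d\cN^\flat(\psi_<)\psi_>\big)=Q\cL v$. This gives the equation, with
\[
f_\la=[\chi_\la,g_{pq}]\pa_p\pa_q\psi_>-(\pa_pg_{pq})\pa_qv-\chi_\la\cR .
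\]
The estimate follows from \eqref{comm} with $\sigma=s-\frac12$, from \eqref{tail} and from Lemma
\ref{lem:split}.
\end{proof}

\section{Diagonalization and resonant normal form}
This section is algebraic: no change of variables is applied to the solution. Set
\[
\mathcal M:=\begin{pmatrix}0&1\\-\cL&0\end{pmatrix},\qquad
\mathcal C:=\frac1{\sqrt2}\begin{pmatrix}\ell^{1/2}&\ii\ell^{-1/2}\\
\ell^{1/2}&-\ii\ell^{-1/2}\end{pmatrix},\qquad E:=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
With $W:=\frac12\ell^{-1/2}(\cL-\ell^2)\ell^{-1/2}\in\cS^1$, which is self-adjoint, we have
\begin{equation}\label{ME}
\sM:=\mathcal C\mathcal M\mathcal C^{-1}=-\ii E\begin{pmatrix}\ell+W&W\\W&\ell+W\end{pmatrix},
\qquad\sM^*E+E\sM=0 .
\end{equation}
Let $\Phi$ be a weight given by Proposition \ref{prop:weight}.

\begin{proposition}{\bf (Formal invariant).}\label{prop:inv}
There is a $2\times2$ matrix $\sA$ with entries in $\cS^0$, of degree at most $r$ and with constant
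term $E\Phi(D)$, such that $\sA=Q\sA Q$ and $\sD\sA\equiv[\sM,\sA]$.
\end{proposition}
\begin{proof}
We compute modulo terms of degree greater than $r$. They form an ideal which is stable under $\sD$.
If $S$ is a matrix, homogeneous of degree $n\ge1$, then $e^S(\sD-\sM)e^{-S}=\sD-\sM'$, where
\begin{equation}\label{lie}
\sM'=e^{\ad_S}\sM+\sum_{p\ge1}\frac1{p!}\ad_S^{p-1}(\sD S),\qquad\ad_S:=[S,\cdot\,].
\end{equation}
All these sums are finite. Consequently $\sD\sA'=[\sM',\sA']$ implies
$\sD\sA=[\sM,\sA]$ for $\sA=e^{-\ad_S}\sA'$.

The terms of degree less than $n$ of $\sM'$ and $\sM$ agree. Index the entries by
$(\sigma,\sigma')\in\{\pm\}^2$. A term $z^\alpha e^{\ii k_\alpha\cdot x}b(D)$ in the entry
$(\sigma,\sigma')$ of $S$ adds, in degree $n$, the term
$z^\alpha e^{\ii k_\alpha\cdot x}(\ii\omega b)(D)$ to the same entry of $\sM$, where
\[
\omega(\xi):=\sigma\ell(\xi+k_\alpha)-\sigma'\ell(\xi)-\tau_\alpha .
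\]
We denote by $a$ the symbol attached to $z^\alpha$ in that entry of the current matrix $\sM$.

\smallskip\noindent{\bf Step 1: block diagonalization.}
If $\sigma\ne\sigma'$, then $|\omega|\gtrsim\la$, since $|\tau_\alpha|\lesssim N\ll\la$. The choice
$b=\ii a/\omega$ gives a matrix $S$ with entries in $\cS^0$ and removes the off-diagonal terms of
degree $n$. By \eqref{lie}, the entries of $\sM'$ are again in $\cS^1$. After doing this for
$n=1,\dots,r$, the matrix is diagonal.

\smallskip\noindent{\bf Step 2: resonant normal form.}
If $\sigma=\sigma'$, then $|\pa^\beta\omega|\lesssim N\la^{-|\beta|}$. Let $\zeta\in C_c^\infty(-1,1)$
be equal to $1$ near $0$, and take
\[
b=\ii a\,\frac{1-\zeta(\omega/\rho)}{\omega}.
\]
Since $\rho^{-1}\preceq1$, the matrix $S$ is diagonal with entries in $\cS^1$. Brackets of diagonal
matrices are scalar commutators. By Lemma \ref{lem:calc}$(i)$, $\ad_S$ therefore preserves the diagonal
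matrices with entries in $\cS^\mu$, for every $\mu$. So $\sM'$ is diagonal with entries in $\cS^1$, and
$a$ has been replaced by $a\,\zeta(\omega/\rho)$. We do this for $n=1,\dots,r$.

Every term $z^\alpha e^{\ii k_\alpha\cdot x}\big(a\,\zeta(\omega/\rho)\big)(D)$ of the final matrix
commutes with $\Phi(D)$. Indeed, suppose that $\Phi(j+k_\alpha)\ne\Phi(j)$. Then $\ell=\La$ at both
points. As $\sigma\tau_\alpha\in\mathcal T_r(N)$ and $|k_\alpha|\le rN$, Proposition \ref{prop:weight}
gives $|\omega(j)|>\rho$, so the symbol vanishes at $j$.

\smallskip\noindent{\bf Step 3: conclusion.}
The constant matrix $\sA'=E\Phi(D)$ satisfies $\sD\sA'=0=[\sM',\sA']$ for the final matrix $\sM'$. We
apply to it the maps $e^{-\ad_S}$ in reverse order. Those of Step 2 preserve the diagonal matrices with
entries in $\cS^0$, and those of Step 1 preserve all matrices with entries in $\cS^0$. Every term of the
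result contains a factor $\Phi(D)$, and its other factors move frequencies by at most $rN$ in total.
Hence $\sA=Q\sA Q$.
\end{proof}

By \eqref{ME}, the matrix $\mathsf E=E\sA$ solves
$\sD\mathsf E+\sM^*\mathsf E+\mathsf E\sM\equiv0$, and so does its adjoint. Define
\[
\mathcal E=\begin{pmatrix}A&C^*\\C&B\end{pmatrix}
:=\tfrac14\,\mathcal C^*(\mathsf E+\mathsf E^*)\,\mathcal C .
\]
The entries $A=A^*\in\cS^1$, $C\in\cS^0$ and $B=B^*\in\cS^{-1}$ have degree at most $r$. Their constant
terms are $\frac12\Phi(D)\La$, $0$ and $\frac12\Phi(D)\La^{-1}$, and $\mathcal E=Q\mathcal EQ$. The
relation $\sD\mathcal E+\mathcal M^*\mathcal E+\mathcal E\mathcal M\equiv0$ reads
\begin{equation}\label{ABC}
\sD B+C+C^*\equiv0,\qquad\sD C+A-B\cL\equiv0,\qquad\sD A-C^*\cL-\cL C\equiv0 .
\end{equation}
The first relation shows that $C+C^*$ is the part of degree at most $r$ of $-\sD B$. Therefore
\begin{equation}\label{CC}
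C+C^*\in\cS^{-1}.
\end{equation}

\section{Energy estimates}

\subsection{Estimates for the NLS}

\begin{proposition}\label{prop:enNLS}
Let $(x_j)$ be as in Lemma \ref{lem:NRNLS} and let $s\ge s_0(d,\nu)$. Under the assumptions of
Proposition \ref{prop:FGI},
\[
\big|\,\|u(t)\|_{H^s}^2-\|u(0)\|_{H^s}^2\big|\lesssim\e^4+t\e^8,\qquad t\in[0,T].
\]
\end{proposition}
\begin{proof}
Put $J:=\sum\jb j^{2s}|w_j|^2$, $H_2:=\sum(|j|^2+V_j)|w_j|^2$ and $H_4:=\frac12\int|w|^4dx$. By
Proposition \ref{prop:FGI},
$\pa_t(\Theta w)=-\ii L\Theta w-\ii\jb D^s(|w|^2w)+O_{L^2}(\e^7)$. Since $L$ is self-adjoint,
\begin{equation}\label{dTheta}
\tfrac d{dt}\|\Theta w\|^2=\{J,H_4\}(w)+O(\e^8).
\end{equation}
This computation is justified by regularizing with $(1+\kappa L)^{-1}$ and letting $\kappa\to0^+$.

Call \emph{good} a polynomial $P=\sum P_\alpha w^\alpha$, homogeneous of degree $n\in\{4,6\}$, whose
monomials satisfy $k_\alpha=0$ and $\sum\sigma_i=0$, and such that
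\[
|P_\alpha|\lesssim\mu_1^{2s-2}\mu_3^{c'}
\]
for some $c'$ independent of $s$. For such monomials $\mu_1\sim\mu_2$. We estimate the two factors with
the largest indices in $\ell^2$ and the others in $\ell^1$. For $s>c'+d+2$ this gives
\begin{equation}\label{good}
|P(w)|\lesssim\|w\|_{H^s}^n,\qquad|dP(w)[f]|\lesssim\|w\|_{H^s}^{n-1}\|f\|_{H^{s-2}} .
\end{equation}

Write $H_4=\sum h_\alpha w^\alpha$, with real bounded coefficients, and set
\[
E_4:=\sum_{\alpha\text{ not paired}}h_\alpha\,\frac{\sum_i\sigma_i\jb{j_i}^{2s}}{\Omega_\alpha}\,w^\alpha .
\]
By \eqref{bracket}, $\{E_4,H_2\}=-\{J,H_4\}$. We claim that
\begin{equation}\label{gain}
\Big|\sum_i\sigma_i\jb{j_i}^{2s}\Big|\lesssim\mu_1^{2s-2}\big(|\Omega_\alpha|+\mu_3^2\big).
\end{equation}
Let $j_1,j_2$ be the two largest indices. If $\sigma_1=\sigma_2$, then
$\mu_1^2\lesssim|\Omega_\alpha|+\mu_3^2$. If $\sigma_1=-\sigma_2$, then
$\big||j_1|^2-|j_2|^2\big|\lesssim|\Omega_\alpha|+\mu_3^2$, and we use the mean value theorem. This
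proves \eqref{gain}. By Lemma \ref{lem:NRNLS}, $E_4$ is good.

The bracket $\{E_4,H_4\}$ is good as well. Each of its monomials comes from a bounded number of
monomials of $E_4$, by replacing one index $j$ with three indices whose signed sum is $j$. This can
decrease $\mu_1$ and $\mu_3$ only by a constant factor. Furthermore $E_4$ and $H_4$ are real valued and
have real coefficients. Their bracket is thus real valued with purely imaginary coefficients, so it
contains no paired monomial. (This is the reversibility cancellation used in \cite{BD,FI21}.) By Lemma
\ref{lem:NRNLS} there is a real valued good $E_6$ with $\{E_6,H_2\}=-\{E_4,H_4\}$.

Combining \eqref{weq}, \eqref{dTheta} and \eqref{good}, we obtain
\[
\tfrac d{dt}\big(\|\Theta w\|^2+E_4+E_6\big)
=\{E_6,H_4\}+d(E_4+E_6)[-\ii T_\Sigma w+R]+O(\e^8)=O(\e^8).
\]
The quantity being differentiated equals $\|u\|_{H^s}^2+O(\e^4)$.
\end{proof}

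\subsection{Estimates for the KG}
We assume Hypothesis \ref{hyp}. Let $\varphi_0$ be smooth and radial, equal to $1$ for $|\xi|\le1/2$
and to $0$ for $|\xi|\ge1$. Set
\[
b(j):=\varphi_0(j/N^2)\La(j)^{2s},\qquad
\phi_\la(\xi):=\big(\varphi_0(\xi/2)-\varphi_0(\xi)\big)\big(|\xi|^2+m\la^{-2}\big)^s .
\]
The functions $\phi_\la$ satisfy the assumptions of Proposition \ref{prop:weight}, and
\begin{equation}\label{decomp}
\|u\|_s^2=\sum_jb(j)|u_j|^2+\sum_\la\la^{2s}\big(\phi_\la(D/\la)u,u\big).
\end{equation}

\subsubsection{High frequencies}

\begin{proposition}\label{prop:high}
For each $\la$ there is a $C^1$ function $\mathcal I_\la(t)$ such that
\begin{gather}
\big|\mathcal I_\la-\big(\phi_\la(D/\la)u,u\big)\big|\lesssim(N^{-1}+N^c\e)\,\mathsf e_\la^2,\label{high1}\\
|\dot{\mathcal I}_\la|\preceq\e^{r+1}\mathsf e_\la^2+\la^{-1/2}\|f_\la\|\,\mathsf e_\la,\label{high2}
\end{gather}
where $c=c(d,m,r)$.
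\end{proposition}
\begin{proof}
Take $A,B,C$ as in \eqref{ABC}, for the weight $\Phi$ associated with $\phi_\la$, and evaluate them at
$z(t)$. Define
\[
\Gamma:=(B\cL)^>+BH,\qquad
\mathcal I_\la:=(B\dot v,\dot v)+2\Re(Cv,\dot v)+\Re\big((A+\Gamma)v,v\big).
\]
The term $\Gamma$ is the correction that prevents the loss of a derivative. By Lemma
\ref{lem:calc}$(ii)$ and \eqref{Hest}, $\|\Gamma\|+\|\dot\Gamma\|\preceq\e^{r+1}\la$.

Since $\phi_\la$ is real and even, and $\chi=1$ on its support,
\[
\big(\phi_\la(D/\la)u,u\big)=\tfrac12\big(\phi_\la(D/\la)\La v,v\big)
+\tfrac12\big(\phi_\la(D/\la)\La^{-1}\dot v,\dot v\big).
\]
The constant terms of $A,B,C$ give the same expression with $\Phi$ in place of
$\phi_\la(\cdot/\la)$. All other terms of $\mathcal I_\la$ are $\preceq\e\,\mathsf e_\la^2$. This proves
\eqref{high1}.

In $\dot{\mathcal I}_\la$, the function $\ddot v$ is only tested against $B\dot v+Cv$, which lies in the
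range of $Q$. Proposition \ref{prop:loc} therefore gives
\[
\dot{\mathcal I}_\la=(K_1\dot v,\dot v)+2\Re(K_2v,\dot v)+\Re(K_3v,v)+2\Re(f_\la,B\dot v+Cv),
\]
where
\begin{align*}
K_1&=\dot B+C+C^*,\\
K_2&=\dot C+A+\tfrac12(\Gamma+\Gamma^*)-B(\cL+H),\\
K_3&=\dot A+\dot\Gamma-C^*(\cL+H)-(\cL+H)C .
\end{align*}
Using \eqref{ABC} and the identity $C^*\cL+\cL C=(C+C^*)\cL+[\cL,C]$, together with its analogue for
$H$, we rewrite these operators as
\begin{align*}
K_1&=(\dot B-\sD B)+(\sD B)^>,\\
K_2&=(\dot C-\sD C)+(\sD C)^>+\tfrac12[\cL,B]^>+\tfrac12[H,B],\\
K_3&=(\dot A-\sD A)+(\sD A)^>+\dot\Gamma-\big((C+C^*)\cL+[\cL,C]\big)^>-(C+C^*)H-[H,C].
\end{align*}
By Lemma \ref{lem:calc}$(i)$ and \eqref{CC}, we have $[\cL,B]\in\cS^0$ and
$(C+C^*)\cL+[\cL,C]\in\cS^1$. Lemma \ref{lem:calc}$(ii)$ and \eqref{Hest} now yield
\[
\|K_1\|\preceq\e^{r+1}\la^{-1},\qquad\|K_2\|\preceq\e^{r+1},\qquad\|K_3\|\preceq\e^{r+1}\la .
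\]
Since $\|B\dot v+Cv\|\preceq\la^{-1/2}\mathsf e_\la$, we obtain \eqref{high2}.
\end{proof}

\subsubsection{Low frequencies}
Here we use a Birkhoff normal form in the manner of \cite{Bam,BG}. We truncate at a frequency much
larger than the support of $b$.

\begin{proposition}\label{prop:low}
There is a $C^1$ function $I(t)$ such that
\[
\Big|I-\sum_jb(j)|u_j|^2\Big|\preceq\e^3,\qquad|\dot I|\preceq\e^{r+3}.
\]
\end{proposition}
\begin{proof}
Let $K:=N^3$, $y:=\Pi_Ku$, and
\[
\mathcal H(y):=\sum_{|j|\le K}\La(j)|y_j|^2+\mathcal P^\flat\big(\La^{-1/2}(y+\bar y)/\sqrt2\big).
\]
Then $\dot y=-\ii\pa_{\bar y}\mathcal H+R_1+R_2$, where $R_1$ and $R_2$ are obtained by applying
$-\frac\ii{\sqrt2}\La^{-1/2}\Pi_K$ to $\cN^\sharp(\psi)$ and to $\cN^\flat(\psi)-\cN^\flat(\Pi_K\psi)$
respectively. Hence
\[
\|R_1\|_s\lesssim K\e^{r+2},\qquad
\|R_2\|\lesssim\e\|\psi-\Pi_K\psi\|_{H^{d+3}}\preceq K^{-s}\e^2 .
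\]

Consider polynomials in $(y_j^\pm)_{|j|\le K}$, of degree bounded in terms of $r$, whose monomials have
zero momentum and degree at least two. Let $\mathscr P$ be the class of those with coefficients
$\preceq1$. Let $\mathscr Q$ be the class of those with coefficients $\preceq\min(\mu_1,N^2)^{2s}$. Thus
$\mathcal H\in\mathscr P$ and $I_0:=\sum b(j)|y_j|^2\in\mathscr Q$.

Zero momentum implies $\mu_2\gtrsim\mu_1$. So, after the deletion of any one index from a monomial, an
index of size $\gtrsim\mu_1$ remains. This has two consequences. First,
$\{\mathscr Q,\mathscr P\}\subset\mathscr Q$; also $\{\mathscr P,\mathscr P\}\subset\mathscr P$, trivially.
Second, if $P\in\mathscr Q$ has no terms of degree less than $n$, then
\begin{equation}\label{Qest}
|P(y)|\preceq\e^n,\qquad|dP(y)[f]|\preceq\e^{n-1}\min\big(\|f\|_s,\;N^{2s}\|f\|\big).
\end{equation}
For the last bound we used $\min(\mu_1,N^2)^{2s}\le N^{2s}\mu_1^s$, and put the weight $\mu_1^s$ on a
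factor $y$.

We compute modulo terms of degree greater than $r+2$, with $\ad_S=\{S,\cdot\}$. By \eqref{bracket} and
Lemma \ref{lem:NR}$(i)$, we can choose successively real valued $S_n\in\mathscr P$, homogeneous of degree
$n=3,\dots,r+2$, such that all the monomials of
\[
\mathcal Z:=e^{\ad_{S_{r+2}}}\cdots e^{\ad_{S_3}}\mathcal H
\]
satisfy \eqref{trivial}. As $b$ is radial, $\{I_0,\mathcal Z\}=0$. Let $I\in\mathscr Q$ be the part of
degree at most $r+2$ of $e^{-\ad_{S_3}}\cdots e^{-\ad_{S_{r+2}}}I_0$. Then $I-I_0$ vanishes to order
three. By the Jacobi identity, $\{I,\mathcal H\}\in\mathscr Q$ vanishes to order $r+3$. From \eqref{Qest}
we get $|I-I_0|\preceq\e^3$ and
\[
|\dot I|\le|\{I,\mathcal H\}|+|dI[R_1]|+|dI[R_2]|\preceq\e^{r+3}+N^{2s}K^{-s}\e^3 .
\]
Finally $N^{2s}K^{-s}=N^{-s}\le\e^r$.
\end{proof}

\section{Proof of the main results}\label{sec:end}

\noindent{\bf Proof of Theorem \ref{thm:NLS}.}
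Local existence and uniqueness in $H^s$ follow from \cite{FI22}; see \cite[Section 8]{FGI} for the
potential. As long as $\|u\|_{H^s}\le2\e$, Proposition \ref{prop:enNLS} gives
\[
\|u(t)\|_{H^s}^2\le\e^2+C(\e^4+t\e^8).
\]
The right hand side is at most $2\e^2$ if $t\le c_0\e^{-6}$ and $c_0,\e$ are small. A continuity argument
concludes the proof. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{thm:KG}.}
For $s$ large, \eqref{KG} is locally well posed for small data in $H^{s+1/2}\times H^{s-1/2}$, and the
solution continues as long as this norm stays small \cite{Kato}. The term generated by $G$ is a smooth
map from $H^{s+1/2}$ to $H^{s-1/2}$, hence a semi-linear perturbation. By time reversal we only consider
$t\ge0$.

Assume Hypothesis \ref{hyp}. We integrate \eqref{high2} in time, multiply by $\la^{2s}$ and sum over
$\la$. By \eqref{ela}, Proposition \ref{prop:loc} and the Cauchy-Schwarz inequality,
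\[
\sum_\la\la^{2s}|\mathcal I_\la(t)-\mathcal I_\la(0)|\preceq T\e^{r+3}\le\e^3 .
\]
Proposition \ref{prop:low} gives in the same way $|I(t)-I(0)|\preceq\e^3$. Together with \eqref{decomp},
\eqref{high1} and \eqref{ela}, this yields
\begin{equation}\label{final}
\big|\,\|u(t)\|_s^2-\|u(0)\|_s^2\big|\le C\big(N^{-1}\e^2+N^{c_*}\e^3\big),\qquad t\in[0,T].
\end{equation}
The exponent $c_*$ results from finitely many operations, whose number depends only on $r$. It depends on
$d,m,r$, but on neither $s$ nor $\delta$. We may therefore choose, in this order,
\[
\delta:=\frac1{c_*+1},\qquad s_0\ge d+4+\frac r\delta,
\]
with $s_0$ also large enough for the local theory, then any $s\ge s_0$, and finally $\e_0$ small. With
$N=\e^{-\delta}$, the right hand side of \eqref{final} is $2C\e^{2+\delta}$. This improves the assumption
$\|u(t)\|_s\le2\e$ to $\|u(t)\|_s\le\frac32\e$. By continuity the solution exists on $[0,\e^{-r}]$ and
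satisfies \eqref{tesi}. \qed

\end{document}
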